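\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{exas}[equation]{Examples}
\newtheorem{que}[equation]{Question}
\newtheorem{rems}[equation]{Remarks}

\def\Z{\mathbb Z}
\def\ve{\varepsilon}
\def\vf{\varphi}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[The range of the bottom of the spectrum]
{The range of the bottom of the spectrum under normal coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bottom of the spectrum of a normal covering of a closed manifold lies between zero, the value for amenable coverings, and the value for the universal covering.
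We show that every number in between occurs if the fundamental group is virtually special, as it is for surfaces and hyperbolic three-manifolds.
The same holds for the volume entropy, and for the bottom of the spectrum over non-compact bases below their essential spectrum.
We also determine the sets of all spectral radii, growth rates, and cogrowth rates of groups with $k$ generators. Each is the full interval allowed by the classical inequalities.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $M\to M_0$ be a normal Riemannian covering of complete and connected manifolds with deck group $\Gamma$, for instance the universal covering of $M_0$.
Each normal subgroup $N$ of $\Gamma$ gives a normal covering space $M_N=N\backslash M$ of $M_0$, and the bottoms of the spectra of the Laplacians satisfy
\begin{align}\label{between}
  \lambda_0(M_0)\le\lambda_0(M_N)\le\lambda_0(M).
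\end{align}
Equality on the left is well understood.
For closed $M_0$, Brooks \cite{Br} showed that it holds exactly if $\Gamma/N$ is amenable.
Ballmann, Matthiesen, and Polymerakis proved that amenability always implies equality \cite{BMP1}.
In \cite{BMP2}, they obtained the converse when the Ricci curvature is bounded from below and the bottom $\lambda_{\ess}(M_0)$ of the essential spectrum exceeds $\lambda_0(M_0)$.
Polymerakis \cite{Po} then removed the curvature assumption.

These theorems say when the bottom of the spectrum moves.
We ask which values it can take.
Call a group \emph{virtually special} if it is finitely generated and some subgroup of finite index embeds into a finitely generated right-angled Artin group.

\begin{thm}\label{main}
Assume that $\Gamma$ is virtually special, and set
\[
  \Lambda=\min\{\lambda_0(M),\lambda_{\ess}(M_0)\}.
\]
Then, for every $t$ with $\lambda_0(M_0)\le t<\Lambda$, there is a normal subgroup $N_t$ of $\Gamma$ such that
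\[
  \lambda_0(M_{N_t})=t.
\]
These subgroups can be chosen such that $N_t\subseteq N_s$ whenever $s\le t$.
\end{thm}

For closed $M_0$, we have $\lambda_{\ess}(M_0)=\infty$.
Then the bottoms of the spectra of the normal coverings $M_N$ fill the whole interval $[0,\lambda_0(M)]$.

\begin{exas}\label{exfirst}
1) The fundamental groups of closed surfaces, of hyperbolic three-manifolds of finite volume \cite{Ag,Wi}, and of closed standard arithmetic hyperbolic manifolds \cite{BHW} are virtually special.
Theorem \ref{main} applies to every complete metric on these manifolds.

2) Let $M_0$ be a hyperbolic manifold of finite volume and dimension $m\in\{2,3\}$.
Then $\lambda_{\ess}(M_0)\ge(m-1)^2/4=\lambda_0(H^m)$; see \cite{BMP2}.
Hence the normal coverings of $M_0$ realize all of $[0,(m-1)^2/4]$.

3) Some hypothesis on $\Gamma$ is needed.
If $M_0$ is a closed irreducible locally symmetric space of non-compact type and higher rank, then only the two values $0$ and $\lambda_0(M)$ occur, by the normal subgroup theorem of Margulis.
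\end{exas}

There is a parallel result for the volume entropy
\[
  \omega(M_N)=\lim_{r\to\infty}\frac1r\log\vol B(x,r),\qquad x\in M_N.
\]

\begin{thm}\label{volume}
Assume that $M_0$ is closed and that $\Gamma$ is virtually special.
Then every number in $[0,\omega(M)]$ is the volume entropy of a normal covering space $M_N$ of $M_0$.
\end{thm}

The discrete versions of these problems are older than the Riemannian ones.
A \emph{group with $k$ generators} is a quotient $F_k/N$ of the free group of rank $k$.
Its \emph{spectral radius} is that of the random walk whose steps are uniformly distributed on the $2k$ letters.
Its \emph{growth rate} and \emph{cogrowth rate} are the upper limits of $\#(B_nN/N)^{1/n}$ and $\#(B_n\cap N)^{1/n}$, where $B_n$ is the ball of radius $n$ in $F_k$.

\begin{thm}\label{groups}
For every $k\ge2$,
\begin{enumerate}
\item the spectral radii of groups with $k$ generators form the interval $[\sqrt{2k-1}/k,1]$;
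\item their growth rates form the interval $[1,2k-1]$;
\item their cogrowth rates, for $N\ne1$, form the interval $(\sqrt{2k-1},2k-1]$.
\end{enumerate}
\end{thm}

The last assertion is a case of a result on critical exponents.
For a group $N$ acting properly and isometrically on a metric space with base point $o$, set
$\delta(N)=\limsup_{r\to\infty}r^{-1}\log\#\{g\in N\mid d(o,go)\le r\}$.

\begin{thm}\label{critical}
Let $\Gamma$ be a non-elementary hyperbolic group which is virtually special and acts properly, cocompactly, and isometrically on a proper geodesic space.
Then the critical exponents of the infinite normal subgroups of $\Gamma$ form the interval $(\delta(\Gamma)/2,\delta(\Gamma)]$.
\end{thm}

This includes the non-elementary convex cocompact groups of isometries of $H^2$ and $H^3$, acting on the convex hulls of their limit sets.

\begin{rems}
1) In Theorems \ref{groups} and \ref{critical}, it is known that no other values occur.
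The bounds on spectral radius and cogrowth are due to Kesten \cite{Ke}, Grigorchuk \cite{Gr1}, and Cohen \cite{Co}.
For the inequality $\delta(N)>\delta(\Gamma)/2$ in the generality of Theorem \ref{critical}, see \cite{AC,MYJ}.
Bonfert-Taylor, Matsuzaki, and Taylor \cite{BMT} gave examples where $\delta(N)$ approaches $\delta(\Gamma)/2$.

2) Grigorchuk and de la Harpe \cite{GH} studied the set of growth rates and showed that it accumulates at $1$.
Erschler \cite{Er} proved that there are continuum many growth rates, and Kassabov and Pak \cite{KP} that there are continuum many spectral radii.
As far as we know, neither set was known to contain an interval.

3) Without normality, one may build the covering space by hand, since it need not have any symmetry.
For the critical exponents of arbitrary subgroups of free groups, density is due to Louvaris, Wise, and Yehuda \cite{LWY}.
See \cite{CLWY} for the realization of all values by arbitrary subgroups of free and surface groups.
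\end{rems}

\begin{exa}\label{exess}
The essential spectrum cannot be left out of Theorem \ref{main}.
Let $P$ be a compact hyperbolic surface of genus two with two geodesic boundary circles of the same length.
Fix an epimorphism $\alpha\colon\pi_1(P)\to F_2$ which kills both circles.
Glue copies $P_i$, $i\in\Z$, of $P$ to a chain $M_0$.
Choose injective endomorphisms $\iota_i$ of $F_2$ such that every injective endomorphism occurs on arbitrarily long runs of consecutive indices.
The maps $\iota_i\circ\alpha$ define a normal covering $M\to M_0$ with deck group $F_2$.

Each component of the preimage of a piece $P_i$ in $M$ is isometric to the covering space of $P$ given by $\alpha$.
The bottom of its Neumann spectrum is positive, by \cite[Theorem 1.1]{Po}, and so $\lambda_0(M)>0$.
On the other hand, any normal subgroup $N\ne1$ contains the image of an injective endomorphism.
Hence arbitrarily long runs of pieces lift to $M_N$, and $\lambda_0(M_N)=0$.
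\end{exa}

The proofs have a common scheme.
We approximate $M$ by a fiber product of finitely many normal coverings, each of which is nearly amenable or, for Theorem \ref{volume}, has nearly subexponential growth.
Removing the factors one at a time lowers the invariant in small steps.
The deck groups which appear are again virtually special, so the procedure can be repeated, and the exact values are attained in the limit.
The main work is to find factors which are individually weak but jointly recover almost the full value of the invariant.

Fiber products are also used in \cite{KP}, under the name of diagonal products.
Our slowly growing factors are built from the groups of \cite{GH}.
We use property A in its familiar role of localizing operator norms.
The passage from right-angled Artin groups to products of free groups is related to work on strong convergence of representations; see \cite{MT,GKMP}.

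\begin{que}
Let $M$ be the universal covering space of an arbitrary closed manifold of negative curvature.
Is every number below and sufficiently close to $\lambda_0(M)$ of the form $\lambda_0(M_N)$?
\end{que}

{\bf Structure of the article.}
Section \ref{secpre} introduces a way of comparing normal subgroups and proves an intermediate value lemma.
The two decomposition theorems are proved in Sections \ref{secame} and \ref{secgro}.
In Section \ref{secfin}, we deduce the results stated above.

\section{Preliminaries}
\label{secpre}

For a Riemannian manifold $M$, the number $\lambda_0(M)$ is the infimum of the Rayleigh quotients $\mathcal R(u)=\int|du|^2/\int|u|^2$ of non-zero Lipschitz functions with compact support.
Furthermore, $\lambda_{\ess}(M)=\sup_A\lambda_0(M\setminus A)$, where $A$ runs through the compact subsets of $M$.
Passing to a covering space does not decrease $\lambda_0$, whether or not the manifolds are complete \cite{BMP1}.

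In the rest of this section, $\Gamma$ is a group with a finite symmetric generating set $S$ and word length $|\cdot|$.
The letters $N$ and $K$ denote normal subgroups.
The Cayley graph of $\Gamma/N$ has edges from $x$ to $xs$, labeled by $s\in S$.

\subsection{Regular representations}
Let $\rho_N$ be the representation of $\Gamma$ on $\ell^2(\Gamma/N)$ given by $(\rho_N(g)\xi)(x)=\xi(xg)$.
For a finitely supported symmetric function $f\ge0$ on $\Gamma$, Kesten's formula \cite{Ke} reads
\begin{align}\label{kesten}
  \|\rho_N(f)\|=\sup_k f^{*2k}(N)^{1/2k}=\lim_{k\to\infty}f^{*2k}(N)^{1/2k},
\end{align}
where $f^{*2k}(N)$ is the sum of the convolution power $f^{*2k}$ over $N$.

Write $\rho_N^\infty$ for the sum of countably many copies of $\rho_N$, and define
\[
  \theta(N,N')=\inf_J\,\max_{s\in S}\|J\rho_{N'}(s)-\rho_N^\infty(s)J\|,
\]
where $J$ runs through the linear isometries from $\ell^2(\Gamma/N')$ into the space of $\rho_N^\infty$.
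The function $\theta$ is not symmetric.
If the maximum above equals $\eta$, then $\|J\rho_{N'}(g)-\rho_N^\infty(g)J\|\le\eta|g|$ for all $g$.
Therefore
\begin{align}\label{norms}
  \|\rho_{N'}(f)\|\le\|\rho_N(f)\|+\theta(N,N')\sum_g|f(g)|\,|g|.
\end{align}

\begin{lem}\label{rules}
The function $\theta$ has the following properties.
\begin{enumerate}
\item\label{ra}
$\theta(N,N'')\le\theta(N,N')+\theta(N',N'')$.
\item\label{rb}
$\theta(N\cap K,N'\cap K)\le\theta(N,N')$.
For finite families, we therefore have $\theta(\bigcap N_i,\bigcap N_i')\le\sum\theta(N_i,N_i')$.
\item\label{rc}
For a homomorphism $\phi$ from a finitely generated group to $\Gamma$, we have
$\theta(\phi^{-1}N,\phi^{-1}N')\le C\theta(N,N')$, with $C$ independent of $N$ and $N'$.
\item\label{rd}
Let $\Gamma'$ be normal of finite index in $\Gamma$, and write $\hat N=\bigcap_{g\in\Gamma}gNg^{-1}$ for normal subgroups $N$ of $\Gamma'$.
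Then $\theta_\Gamma(\hat N,\hat N')\le C\theta_{\Gamma'}(N,N')$, with $C$ independent of $N$ and $N'$.
\item\label{re}
If $\Gamma/N$ is amenable, then $\theta(N,\Gamma)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For \eqref{ra}, compose one isometry with a sum of copies of the other.
All orbits of $\Gamma$ on $\Gamma/N\times\Gamma/K$ are isomorphic to $\Gamma/(N\cap K)$.
Hence $\rho_N\otimes\rho_K$ is a multiple of $\rho_{N\cap K}$, and we get \eqref{rb} by restricting $J\otimes1$ to a copy of $\rho_{N'\cap K}$.
Similarly, $\rho_N\circ\phi$ is a multiple of $\rho_{\phi^{-1}N}$.
This gives \eqref{rc}, where $C$ is the maximal length of the image of a generator.

For \eqref{rd}, apply \eqref{rc} to the conjugations by coset representatives of $\Gamma'$.
With \eqref{rb}, this yields $\theta_{\Gamma'}(\hat N,\hat N')\le C\theta_{\Gamma'}(N,N')$.
The representations of $\Gamma$ associated to $\hat N$ and $\hat N'$ are induced from those of $\Gamma'$.
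In an induced representation, $s\in S$ permutes $[\Gamma:\Gamma']$ summands and acts on them by elements of a fixed finite subset of $\Gamma'$.
So we may use the same isometry on each summand.
Finally, \eqref{re} states that $\rho_N$ has almost invariant unit vectors.
\end{proof}

\subsection{Partitions}
An \emph{$\ve$-partition} of a graph is a countable family of functions $\vf_i\ge0$ on its vertices such that $\sum\vf_i^2=1$ and such that the \emph{variation}
$\sum_i|\vf_i(x)-\vf_i(y)|^2$ along each edge $xy$ is at most $\ve^2$.
The \emph{product} of finitely many partitions consists of all products of one function from each of them.
Its variation along an edge is at most the sum of the variations of the factors, because $1-\prod a_j\le\sum(1-a_j)$ for $a_j\in[0,1]$.

Every countable tree has, for each integer $p\ge1$, a $\sqrt{2/p}$-partition whose supports have diameter less than $2p$.
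To see this, attach a ray to the tree.
Let $\vf_y(x)=p^{-1/2}$ if $y$ is one of the first $p$ vertices on the geodesic from $x$ to the end of that ray, and $\vf_y(x)=0$ otherwise.

Let $N\subseteq N'$.
We say that $U\subseteq\Gamma/N'$ \emph{lifts to $\Gamma/N$} if the label of every closed path with vertices in $U$ represents an element of $N$.
In that case, there is a section $\sigma\colon U\to\Gamma/N$ with $\sigma(xs)=\sigma(x)s$ whenever $x,xs\in U$.

\begin{lem}\label{lift}
If the Cayley graph of $\Gamma/N'$ has an $\ve$-partition whose supports lift to $\Gamma/N$, then $\theta(N,N')\le\ve$.
\end{lem}

\begin{proof}
Let $\sigma_i$ be a section over the support of $\vf_i$.
Define $J1_x$ to be the vector whose $i$-th component is $\vf_i(x)1_{\sigma_i(x)}$.
It is a unit vector supported over $x$, so $J$ is an isometry.
The vector $J1_{xs}-\rho_N^\infty(s^{-1})J1_x$ is supported over $xs$, and its squared norm is the variation along the edge from $x$ to $xs$.
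For fixed $s$, these vectors are pairwise orthogonal, and the claim follows.
\end{proof}

\subsection{Two classes of groups}
\label{suscla}
Let $\cP$ be the class of finitely generated groups with a subgroup of finite index which embeds into a finite product of free groups of finite rank.
Groups in $\cP$ are virtually special.
Both $\cP$ and the class of virtually special groups are closed under finite products, finitely generated subgroups, and overgroups of finite index.

We use the following known facts.
Every finitely generated subgroup of a free group is \emph{separable}, that is, an intersection of subgroups of finite index \cite{Ha}.
Right-angled Artin groups are linear \cite{HW} and hence residually finite.
They have property A \cite{CN}: for each $\ve>0$, the Cayley graph has an $\ve$-partition with supports of uniformly bounded diameter.
They also have the property of rapid decay \cite{CR}, which passes to finitely generated subgroups and to overgroups of finite index \cite{Jo}.
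Thus, if $\Gamma$ is virtually special, there is a polynomial $P$ with
\begin{align}\label{rapid}
  \|\rho_1(f)\|\le P(r)\|f\|_2
\end{align}
for all functions $f$ supported in the ball of radius $r$.
Here $1$ denotes the trivial subgroup.

\subsection{Intermediate values}
Consider the following conditions on a real valued function $I$ on the set of normal subgroups of $\Gamma$.
\begin{enumerate}
\item[(I1)]
If $N\subseteq N'$, then $I(N)\ge I(N')$.
\item[(I2)]
If $N_1\subseteq N_2\subseteq\dots$, then $I(\bigcup N_n)=\lim I(N_n)$.
\item[(I3)]
If $\Gamma/N$ is virtually special and $\ve>0$, then there are $N_1,\dots,N_k\supseteq N$ with virtually special quotients such that, for all $j$ and all $K$,
\[
  I(K\cap N_j)\le I(K)+\ve
  \quad\text{and}\quad
  I(N)\le I(N_1\cap\dots\cap N_k)+\ve.
\]
\end{enumerate}
Each of these conditions is preserved under uniform limits.

\begin{lem}\label{ivt}
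Let $\Gamma$ be virtually special, and let $I$ satisfy {\rm(I1)--(I3)}.
Then there are normal subgroups $N_t$, $I(\Gamma)\le t\le I(1)$, with $I(N_t)=t$ and with $N_t\subseteq N_s$ for $s\le t$.
\end{lem}

\begin{proof}
Let $N\subseteq N'$ have virtually special quotients, and choose $N_1,\dots,N_k$ as in (I3).
All members of the chain
\[
  N'\supseteq N'\cap N_1\supseteq\dots\supseteq N'\cap N_1\cap\dots\cap N_k\supseteq N
\]
have virtually special quotients.
By (I3) and, for the last step, (I1), the function $I$ increases by at most $\ve$ in each step.

Start with the chain $\Gamma\supseteq1$.
For $\ve=1,1/2,1/3,\dots$ in turn, refine every step of the current chain in this way.
The result is a countable chain $\mathcal D$ such that $I(\mathcal D)$ is dense in $[I(\Gamma),I(1)]$.
For $t<I(1)$, let $N_t$ be the union of all $N\in\mathcal D$ with $I(N)>t$.
It is the union of an increasing cofinal sequence of such subgroups.
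Hence $I(N_t)=t$, by (I1) and (I2).
For $t=I(1)$, take the trivial subgroup.
\end{proof}

\section{Nearly amenable quotients}
\label{secame}

\begin{thm}\label{decomp}
Let $\Gamma$ be virtually special and $\ve>0$.
Then there are normal subgroups $N_1,\dots,N_k$ with $\Gamma/N_j\in\cP$ such that
\[
  \theta(N_j,\Gamma)\le\ve\quad\text{for all $j$}
  \qquad\text{and}\qquad
  \theta(1,N_1\cap\dots\cap N_k)\le\ve.
\]
\end{thm}

We begin with a free group $F$ of finite rank, where $S$ consists of a basis and its inverses.
Let $X$ be the Cayley tree.
We will choose, in this order, an integer $R$, a finite set $\cT$ of height functions, integers $p$ and $n$, and a subgroup $K$ of finite index.
It is important that the number of height functions does not depend on $K$.

\subsection{Height functions}
Fix an integer $R\ge\max\{2,2\pi^2/\ve^2\}$.
Let $K_0$ be a normal subgroup of finite index without non-trivial elements of length at most $2R$.
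For a reduced word $w$ of length $2R$ and $q\in F/K_0$, the path in $K_0\backslash X$ with label $w$ and origin $q$ is then embedded.
For $x\in F$, let $\tau_{w,q}(x)\in\Z$ count how often the projection of a path from $1$ to $x$ traverses edges of this embedded path, with backward traversals counted negatively.
These functions have the following properties.
\begin{enumerate}
\item[(H1)]
Along an edge of $X$, each $\tau_{w,q}$ changes by at most one.
For a fixed edge and fixed $w$, it changes for at most $2R$ values of $q$.
\item[(H2)]
Along every reduced path of length $2R$ in $X$, some $\tau_{w,q}$ increases by $2R$.
\item[(H3)]
We have $\tau_{w,q}(gx)=\tau_{w,q}(g)+\tau_{w,q}(x)$ for $g\in K_0$.
Every left translate of $\tau_{w,q}$ differs from some $\tau_{w,q'}$ by a constant.
\end{enumerate}
Let $\cT_w$ be the set of maps $F\to\Z/3R$ of the form $\tau_{w,q}+j\bmod 3R$, where $q\in F/K_0$ and $j\in\Z$.
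It is finite and invariant under left translations.
Set $\cT=\bigcup_w\cT_w$, and let $K_1\subseteq K_0$ be a normal subgroup of finite index in $F$ which fixes each element of $\cT$.
Choose integers
\begin{align}\label{pn}
  p\ge 8\,\#\cT/\ve^2
  \quad\text{and}\quad
  n=2Rp\,\#\cT.
\end{align}

\subsection{Cells and trees}
Divide $\Z/3R$ into three arcs of $R$ consecutive residues, and let $\tau\in\cT$.
A \emph{cell} of $\tau$ is a component of the subgraph of $X$ spanned by the preimage of one arc.
A \emph{double cell} is defined in the same way with the union of two arcs.
The defining arcs are regarded as part of the data.
Every cell lies in exactly two double cells.
If an edge of $X$ joins two different cells, then exactly one double cell contains both.

The stabilizer in $K_1$ of a cell or double cell acts on it freely and with finite quotient.
It is therefore finitely generated and hence separable.
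Up to the action of $K_1$, there are only finitely many pairs $C\ne C'$ of cells, or of double cells, of the same $\tau\in\cT$ with $d(C,C')\le n$.
For each pair, the set $\{g\in K_1\mid gC=C'\}$ is empty or a non-trivial coset of the stabilizer of $C$.
Hence there is a normal subgroup $K\subseteq K_1$ of finite index in $F$ such that
\begin{enumerate}
\item[(K1)]
no such pair $C,C'$ lies in a single $K$-orbit;
\item[(K2)]
$K$ has no non-trivial element of length at most $n$.
\end{enumerate}

Let $T_\tau$ be the bipartite incidence graph of the cells and double cells of $\tau$.
Define a $K$-equivariant map $X\to T_\tau$ as follows.
A vertex is sent to its cell, and an edge within a cell is collapsed.
An edge between two different cells is sent to the path of length two through their common double cell.

This map descends to a map from $K\backslash X$ to the finite connected graph $Z_\tau=K\backslash T_\tau$.
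Let $N_\tau$ be the kernel of the induced homomorphism from $K$ to the free group $\pi_1(Z_\tau)$.
Lifting to the universal covering tree of $Z_\tau$, we get a $2$-Lipschitz map
\[
  f_\tau\colon N_\tau\backslash X\to\tilde Z_\tau.
\]
Conjugation by elements of $F$ permutes the subgroups $N_\tau$ with $\tau\in\cT_w$.
Hence
\[
  N_w=[K,K]\cap\bigcap_{\tau\in\cT_w}N_\tau
\]
is normal in $F$.
Since $K/N_w$ embeds into the product of the free abelian group $K/[K,K]$ with the groups $\pi_1(Z_\tau)$, we have $F/N_w\in\cP$.
The next two lemmas prove Theorem \ref{decomp} for $F$.

\begin{lem}\label{weak}
We have $\theta(N_w,F)\le\ve$ for every $w$.
\end{lem}

\begin{proof}
The group $F/[K,K]$ is virtually abelian.
By Lemma \ref{rules}, it therefore suffices to show that $\theta(N_w,[K,K])\le\ve$.

Let $\psi\in\ell^2(\Z)$ be the unit vector which is a positive multiple of $\sin(\pi j/(R+1))$ for $1\le j\le R$ and vanishes elsewhere.
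Then $\|\psi-\psi(\cdot+1)\|^2\le\pi^2/R^2$.
By (H3), each $\tau_{w,q}$ descends to $F/[K,K]$.
The functions $\psi(\tau_{w,q}+j)$, $j\in\Z$, form a partition there.
Take the product of these partitions over all $q$.
By (H1), its variation along an edge is at most $2R\pi^2/R^2\le\ve^2$.

A closed path in one of its supports lifts to a path in $X$ from some $x$ to $gx$, where $g\in[K,K]$.
Along this path, each $\tau_{w,q}$ stays in a set of $R$ consecutive integers.
So, for each $\tau\in\cT_w$, the path lies in a single double cell $D$.
Since $D$ contains $x$ and $gx$, we have $gD=D$.
If $C$ is the cell of $x$, then the image of the path in $T_\tau$ is homotopic to the path $C,D,gC$.
The two edges of the latter are equivalent under $g$, so its image in $Z_\tau$ is contractible.
Thus $g\in N_w$.
We have shown that the supports lift to $F/N_w$, and Lemma \ref{lift} applies.
\end{proof}

\begin{lem}\label{strong}
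For $N=\bigcap_wN_w$, we have $\theta(1,N)\le\ve$.
\end{lem}

\begin{proof}
We first show that, for any $x,y\in F$ at distance $n$, there is a $\tau\in\cT$ with
\begin{align}\label{far}
  d(f_\tau(x),f_\tau(y))\ge2p.
\end{align}
Cut the reduced path $\gamma$ from $x$ to $y$ into $p\,\#\cT$ pieces of length $2R$.
By (H2), some element of $\cT$ takes $2R+1$ different values on any given piece.
Hence there is a $\tau\in\cT$ such that at least $p$ of the pieces are not contained in a double cell of $\tau$.

Let $C_0,\dots,C_m$ be the successive cells of $\tau$ along $\gamma$, and let $D_i$ be the double cell containing $C_{i-1}$ and $C_i$.
Cells and double cells are subtrees of $X$, so each of them meets $\gamma$ in a connected set.
Hence the $C_i$ are distinct, and $D_i=D_j$ with $i<j$ implies $D_i=D_{i+1}=\dots=D_j$.
After erasing backtracks, the image $C_0,D_1,C_1,\dots,D_m,C_m$ of $\gamma$ in $T_\tau$ is therefore an embedded path of length $2m'$, where $m'$ is the number of distinct $D_i$.
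The path $\gamma$ is a concatenation of $m'$ subpaths, each of which lies in a double cell.
Each of our $p$ pieces has a break point of this concatenation in its interior, so $m'>p$.
By (K1), the embedded path remains embedded in $Z_\tau$.
Its lift to $\tilde Z_\tau$ is thus a geodesic, and \eqref{far} follows.

On each tree $\tilde Z_\tau$, take a $\sqrt{2/p}$-partition with supports of diameter less than $2p$.
Pull these partitions back to $F/N$ by the maps $f_\tau$ and form their product.
By \eqref{pn}, its variation along an edge is at most $8\,\#\cT/p\le\ve^2$.
Suppose that one of its supports contains a closed path whose label is non-trivial in $F$.
The reduction of this path lies in the same support.
Its label belongs to $K$, so its length exceeds $n$, by (K2).
Now \eqref{far}, applied to the first $n$ edges, contradicts the bound on the diameters.
Hence the supports lift to $F$, and we conclude with Lemma \ref{lift}.
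\end{proof}

\subsection{Virtually special groups}
\begin{proof}[Proof of Theorem \ref{decomp}]
Call a finitely generated group \emph{decomposable} if it satisfies the conclusion for every $\ve>0$.
By Lemma \ref{rules}\eqref{rc}, this does not depend on the generating set.
The same lemma gives three permanence properties.
\begin{enumerate}
\item[(a)]
A finitely generated subgroup of a finite product of decomposable groups is decomposable.
For this, pull back the subgroups $N_j$ along the projections, and use \eqref{rc} and \eqref{rb}.
\item[(b)]
A group with a decomposable subgroup $\Gamma'$ of finite index is decomposable.
By (a), we may assume that $\Gamma'$ is normal.
Then replace each $N_j$ by $\hat N_j$, and use \eqref{rd}, \eqref{re}, and \eqref{ra}.
\item[(c)]
If $\Gamma$ has decomposable quotients $\Gamma/N$ with arbitrarily small $\theta(1,N)$, then $\Gamma$ is decomposable, by \eqref{ra}.
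\end{enumerate}
By (a) and (b), it remains to treat a right-angled Artin group $A$.
We use induction on the number of standard generators.
Let $t$ be one of them.
Let $A_0$ be generated by the others, and $L\subseteq A_0$ by those which commute with $t$.
From the presentation of $A$, we get
\[
  A=F(A_0/L)\rtimes A_0,
\]
where $F(A_0/L)$ is free on the set of cosets, and $aL$ corresponds to $ata^{-1}$.

Choose an $\ve$-partition of $A_0$ whose supports have diameter at most some $r$.
The subgroup $L$ is the fixed point set of a retraction of the residually finite group $A_0$, and hence it is separable.
So there is a normal subgroup $K$ of finite index in $A_0$ such that all elements of $LK$ of length at most $r$ belong to $L$.
Consider the quotient
\[
  A/N=F(A_0/LK)\rtimes A_0.
\]
It embeds into the product of $A_0$ with the virtually free group $F(A_0/LK)\rtimes(A_0/K)$.
By the inductive hypothesis, (a), and (b), it is decomposable.

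Pull the partition back from $A_0$ to $A/N$.
A closed path over a support $U\subseteq A_0$ lifts to a path in $A$ from some $(u,a)$ to $(uv,a)$, where $v$ is a word in the letters $bL$ with $b\in U$.
Different letters of this kind remain different in $A_0/LK$, by the choice of $K$.
Since $v$ becomes trivial in $F(A_0/LK)$, we get $v=1$.
Thus $\theta(1,N)\le\ve$ by Lemma \ref{lift}, and (c) finishes the proof.
\end{proof}

\section{Quotients of slow growth}
\label{secgro}

Let $\Gamma$ act properly, cocompactly, and isometrically on a proper geodesic space with base point $o$.
Set $\ell(g)=d(o,go)$ and $B(r)=\{g\in\Gamma\mid\ell(g)\le r\}$.
The function $\ell$ is comparable to the word length, up to multiplicative and additive constants.
By subdividing geodesics, we find a constant $C_0$ with
\begin{align}\label{subdiv}
  B(kr)\subseteq B(r+C_0)^k
\end{align}
for all $r>0$ and integers $k\ge1$.
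Let $\beta_N(r)$ be the cardinality of the image of $B(r)$ in $\Gamma/N$.
By \eqref{subdiv}, the \emph{growth exponent}
\begin{align}\label{omega}
  \omega(N)=\lim_{r\to\infty}\frac1r\log\beta_N(r)=\inf_{r>0}\frac1r\log\beta_N(r+C_0)
\end{align}
is well defined.
It satisfies (I1).
For an increasing sequence $N_n$ with union $N$ and fixed $r$, we have $\beta_{N_n}(r)=\beta_N(r)$ for large $n$.
Hence \eqref{omega} also gives (I2).
Moreover, $\beta_{K\cap N}\le\beta_K\beta_N$, so that
\begin{align}\label{subadd}
  \omega(K\cap N)\le\omega(K)+\omega(N).
\end{align}
The group $\Gamma/N$ acts in the same manner on the quotient space by $N$, and its balls are the images of the $B(r)$.
We may therefore replace $\Gamma$ by a quotient in what follows.

\begin{thm}\label{slow}
Let $\Gamma$ be virtually special and $\ve>0$.
Then there are normal subgroups $N_1,\dots,N_k$ with $\Gamma/N_j\in\cP$ such that
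\[
  \omega(N_j)\le\ve\quad\text{for all $j$}
  \qquad\text{and}\qquad
  \omega(N_1\cap\dots\cap N_k)\ge\omega(1)-\ve.
\]
\end{thm}

The first ingredient is the approximation of Grigorchuk's group from \cite{GH}.

\begin{lem}\label{grig}
For every $\ve>0$, there is a group $H\in\cP$, generated by four involutions $\mathsf a,\mathsf b,\mathsf c,\mathsf d$, whose word metric has growth exponent less than $\ve$, and an element $y\in H$ such that $y$ and $\mathsf by$ freely generate a free semigroup.
\end{lem}

\begin{proof}
Let $H_0$ be the free product of $\{1,\mathsf a\}$ with the Klein four-group $\{1,\mathsf b,\mathsf c,\mathsf d\}$.
Map it to $H_0^2\rtimes\Sym\{0,1\}$ by sending $\mathsf a$ to the transposition and
\[
  \mathsf b\mapsto(\mathsf a,\mathsf c),\quad
  \mathsf c\mapsto(\mathsf a,\mathsf d),\quad
  \mathsf d\mapsto(1,\mathsf b).
\]
Iteration gives homomorphisms $H_0\to H_0^{2^n}\rtimes\Sym(\{0,1\}^n)$, with images $H_n\in\cP$.
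By Grigorchuk's solution of the word problem, their kernels increase to the kernel of the map from $H_0$ onto the first Grigorchuk group, and this group has subexponential growth \cite{Gr2,GH}.
By (I2), the growth exponents of the $H_n$ tend to zero.

Let $H=H_n$, where $n$ is a large multiple of three.
The coordinate at $1^n$ is a homomorphism from the stabilizer of $1^n$ to $H_0$.
For $n=1$, it sends $\mathsf{aba},\mathsf b,\mathsf c,\mathsf d$ to $\mathsf a,\mathsf c,\mathsf d,\mathsf b$.
By induction, it is surjective for all $n$, and it sends $\mathsf b$ to $\mathsf b$ when $n$ is a multiple of three.
Choose a preimage $y$ of $\mathsf{ca}$.
Then $\mathsf by$ is sent to $\mathsf{da}$, and all positive words in $\mathsf{ca}$ and $\mathsf{da}$ are reduced in $H_0$.
\end{proof}

The group $H$ grows slowly, but it stores one bit for each occurrence of $y$.
We now let many copies of $H$ work in parallel, each storing a different bit of a long word.

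\begin{lem}\label{record}
Let $F$ be free of finite rank at least two, $z\in F$ be non-trivial and cyclically reduced, and $\ve>0$.
Then there is a constant $C$ with the following property.
For all large $n$ and every probability measure $\nu$ on the elements of length at most $n$, there exist
\begin{enumerate}
\item a subset $W\subseteq F$ with $\nu(W)\ge n^{-C}$;
\item elements $h,h'\in F$, each a product of at most $C$ conjugates $uzu^{-1}$ with $|u|\le C\log n$;
\item finitely many quotients of $F$ in $\cP$, each with growth exponent at most $\ve$ with respect to the basis of $F$,
\end{enumerate}
such that, for each $k$, any sequence $g_1,\dots,g_{2k}\in W$ is determined by the images of
\begin{align}\label{word}
  g_1hg_2^{-1}h'\,g_3hg_4^{-1}h'\cdots g_{2k-1}hg_{2k}^{-1}h'
\end{align}
in these quotients.
\end{lem}

\begin{proof}
Take $H$ and $y$ from Lemma \ref{grig}, with growth exponent less than $\ve/17$.

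\emph{Choice of $W$.}
Embed $F$ into $\SL_2(\Z)$.
The entries of a matrix grow at most exponentially with its word length.
Hence a non-trivial element of length at most $n$ becomes trivial modulo at most $O(n)$ primes.
Moreover, if $a\ge4$ is a large constant, then no non-trivial element of length at most $4\log_2n$ becomes trivial modulo a prime $p\ge n^a$.
A reduced word of length at most $n$ has at most $n^2$ non-empty subwords, and the number of primes in $[n^a,2n^a]$ is of order $n^a/\log n$.
By averaging, there is such a prime with the following property, where $Y_0$ denotes the Cayley graph of the image of $F$ in $\SL_2(\Z/p)$:
the reduced words which label embedded paths in $Y_0$ have mass at least $1/2$.

Start all these paths at the vertex $1$.
Since $Y_0$ has at most $8n^{3a}$ vertices, the paths ending at a suitable vertex $q$ have mass at least $1/(16n^{3a})$.
For large $n$, every ball of radius $2\log_2n$ in $Y_0$ contains at least $4n$ edges, whereas each path has at most $n$ edges.
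So the ball about $1$ contains an edge which is used by at most a quarter of these paths, counted by mass.
The same holds for the ball about $q$.
Delete these two edges, which may coincide.
Let $W$ be the set of labels of those of our paths from $1$ to $q$ which avoid them.
Then $\nu(W)\ge1/(32n^{3a})$.

\emph{Choice of the quotients.}
The deletion leaves at most four vacant half-edges.
At each of them, attach a \emph{bouquet}, consisting of a new edge with the missing label, then a finite tree with four leaves, and then a cycle labeled $z$ at each leaf.
Since $F$ has rank at least two, this can be done with trees of bounded size, and such that no vertex has two outgoing edges with the same label.
Each basis element now defines a partial injection of the finite vertex set $Y$.
Extend these injections to permutations by adding edges.
We get the Schreier graph of an action of $F$ on $Y$.

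In each bouquet, mark one edge on each of the four cycles, by $\mathsf a$, $\mathsf b$, $\mathsf c$, and $\mathsf d$, respectively.
Let $e$ be any edge of $Y_0$ which was not deleted, and mark it by $\mathsf b$.
For each starting vertex, record the endpoint of the path with a given label and the product of the marks along it.
This defines a homomorphism
\[
  \phi_e\colon F\to H^Y\rtimes\Sym(Y),
\]
whose image belongs to $\cP$.
At most $17$ edges are marked.
So, if $|g|\le r$, the lengths of the coordinates of $\phi_e(g)$ in $H$ add up to at most $17r$.
Balls of radius $j$ in $H$ have at most $C_1\exp(\ve j/17)$ elements, for some constant $C_1$.
Hence the ball of radius $r$ in $\phi_e(F)$ has at most
\[
  (\#Y)!\,\big(C_1(17r+1)\big)^{\#Y}\exp(\ve r)
\]
elements, and the growth exponent of $\phi_e(F)$ is at most $\ve$.

\emph{Choice of $h$ and $h'$.}
From $q$, follow a shortest path in $Y_0$ towards the nearest deleted edge.
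Enter the bouquet attached there, go around its cycles in the order given by a fixed word for $y$, and return to $q$ on the same path.
Let $h$ be the label of this loop, and define $h'$ in the same way at the vertex $1$.
Both have the form required in (2).
The product of the marks along either loop is $y$ or $\mathsf by\mathsf b$, according to whether its initial path avoids $e$ or not.

Now follow the word \eqref{word} from the vertex $1$.
The product of the marks is
\[
  \mathsf b^{\alpha_1}y\,\mathsf b^{\alpha_2}y\cdots\mathsf b^{\alpha_{2k}}y\,\mathsf b^{\alpha},
\]
with exponents in $\Z/2$.
Here $\alpha$ does not depend on the sequence $g_1,\dots,g_{2k}$.
Up to a summand which does not depend on the sequence either, $\alpha_i$ is the number of times the path of $g_i$ uses $e$.
By Lemma \ref{grig}, the product determines all $\alpha_i$.
As $e$ varies, we recover the set of edges of the path of each $g_i$.
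An embedded path starting at $1$ is determined by its set of edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}]
We first reduce to the case $\Gamma\in\cP$.
Let $f$ be the indicator function of $B(r)$.
By \eqref{rapid}, \eqref{norms}, and Theorem \ref{decomp}, there is a polynomial $P$, and for each $r$ a normal subgroup $N$ with $\Gamma/N\in\cP$, such that
\[
  \|\rho_N(f)\|\le P(r)\beta_1(r)^{1/2}.
\]
The push-forward of $f^{*k}$ to $\Gamma/N$ has $\ell^1$-norm $\beta_1(r)^k$ and $\ell^2$-norm at most $\|\rho_N(f)\|^k$.
Its support has at most $\beta_N(kr)$ elements.
By the Cauchy--Schwarz inequality, $\beta_N(kr)\ge(\beta_1(r)/P(r)^2)^k$.
Thus $\omega(N)$ is arbitrarily close to $\omega(1)$ if $r$ is large, and we may replace $\Gamma$ by $\Gamma/N$.

So let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$ which lies in a product $F^{(1)}\times\dots\times F^{(m)}$ of free groups of finite rank.
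We may assume that $\omega(1)>0$, that $m$ is minimal, and that $\Gamma'$ projects onto each factor.
Then $\Gamma'\cap F^{(i)}$ is a non-trivial normal subgroup of $F^{(i)}$.
Choose a cyclically reduced element $z_i\ne1$ in it.
Any $u\in F^{(i)}$ has a preimage in $\Gamma'$ of length $O(|u|)$.
Hence $uz_iu^{-1}\in\Gamma'$ and
\begin{align}\label{conj}
  \ell(uz_iu^{-1})=O(|u|+1).
\end{align}

Fix $\ve'>0$, and let $r$ be large.
The set $\Gamma'\cap B(r)$ has $\exp(\omega(1)r+o(r))$ elements, and their coordinates have word length at most $n=O(r)$.
We shrink this set once for each factor.
For a cyclic factor, we keep the elements with the most frequent value of that coordinate.
For a non-cyclic factor $F^{(i)}$, we apply Lemma \ref{record} with $z_i$ and $\ve'$ to the distribution of the $i$-th coordinate on the current set, and keep the elements whose coordinate lies in $W$.
Each step loses at most a polynomial factor in $r$.
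The final set $E$ still has $\exp(\omega(1)r+o(r))$ elements, and these are determined by their non-cyclic coordinates.

Let $h$ and $h'$ be the products, over the non-cyclic factors, of the elements supplied by the lemma.
They lie in $\Gamma'$ and have length $O(\log r)$, by \eqref{conj}.
Let $K_j$ be the kernels of the maps from $\Gamma'$ onto the quotients supplied by the lemma, and set $N_j=\bigcap_{g\in\Gamma}gK_jg^{-1}$.
Then $\Gamma/N_j\in\cP$.
The products \eqref{word} with $g_1,\dots,g_{2k}\in E$ are pairwise different modulo $\bigcap N_j$, and their lengths are at most $2k(r+O(\log r))$.
Hence
\[
  \omega\Big(\bigcap_jN_j\Big)\ge\frac{\log\#E}{r+O(\log r)}\ge\omega(1)-\ve
\]
for large $r$.

It remains to bound $\omega(N_j)$.
An element of $\Gamma'$ is determined modulo $N_j$ by the images in $\Gamma'/K_j$ of its conjugates under fixed coset representatives of $\Gamma'$.
If the element has length at most $s$, then the coordinates of these conjugates have word length $O(s+1)$.
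Since $\Gamma'$ has finite index, we get $\omega(N_j)\le C\ve'$, where $C$ depends only on $\ell$ and the embedding of $\Gamma'$.
So it suffices to take $\ve'=\ve/C$.
\end{proof}

\section{From quotients to coverings}
\label{secfin}

Let $M\to M_0$ and $\Lambda$ be as in Theorem \ref{main}, and set
\[
  I(N)=\min\{\lambda_0(M_N),\Lambda\}.
\]
As in \cite{BMP2}, the essential spectrum serves to confine test functions to the preimage of a compact part of $M_0$.

\begin{prop}\label{transfer}
For every $\ve>0$, there is an $\eta>0$ such that $I(N)\le I(N')+3\ve$ for all normal subgroups with $\theta(N,N')<\eta$.
\end{prop}

\begin{proof}
Write $\lambda'=\lambda_0(M_{N'})$.
We may assume that $\lambda'<\Lambda-3\ve$.

We first find a compact set $D\subseteq M_0$, independent of $N'$, and a test function $u$ on $M_{N'}$ with support over $D$ and $\mathcal R(u)\le\lambda'+2\ve$.
If $M_0$ is compact, take $D=M_0$.
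Otherwise choose a compact set $A$ with $\lambda_0(M_0\setminus A)\ge\Lambda-\ve$.
By completeness, there are Lipschitz functions $\chi_1,\chi_2$ on $M_0$ with
\[
  \chi_1^2+\chi_2^2=1
  \quad\text{and}\quad
  |d\chi_1|^2+|d\chi_2|^2\le\ve,
\]
where $\chi_1$ has compact support $D$ and $\chi_2$ vanishes near $A$.
Lift them to $M_{N'}$, and let $v$ be a test function with $\mathcal R(v)\le\lambda'+\ve$.
Then
\[
  \int|d(\chi_1v)|^2+\int|d(\chi_2v)|^2
  \le(\lambda'+2\ve)\Big(\int|\chi_1v|^2+\int|\chi_2v|^2\Big).
\]
The function $\chi_2v$ either vanishes or has Rayleigh quotient at least $\Lambda-\ve>\lambda'+2\ve$.
Hence $u=\chi_1v$ is as required.

Define $U\colon M\to\ell^2(\Gamma/N')$ by $U(x)(gN')=u(N'gx)$.
Then $U(gx)=\rho_{N'}(g)U(x)$, and the integrals of $\|U\|^2$ and $\|dU\|^2$ over $M_0$ are those of $|u|^2$ and $|du|^2$ over $M_{N'}$.
Fix a smooth function $\vf\ge0$ on $M$ with compact support such that $\sum_g\vf(g^{-1}x)=1$ near the preimage of $D$.
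Let $J$ be an isometry which shows that $\theta(N,N')<\eta$, and set
\[
  J_g=\rho_N^\infty(g)J\rho_{N'}(g)^{-1},
  \qquad
  \Phi(x)=\sum_g\vf(g^{-1}x)J_g.
\]
If both $g$ and $g'$ contribute to the sum at some point, then $g^{-1}g'$ lies in a fixed finite set, and so $\|J_g-J_{g'}\|\le C\eta$.
Here and below, $C$ depends only on $\vf$ and the generating set.
Over $D$, the operator $\Phi(x)$ is a convex combination of such isometries.
Therefore
\[
  (1-C\eta)\|\xi\|\le\|\Phi(x)\xi\|\le\|\xi\|
  \quad\text{and}\quad
  \|d\Phi(x)\|\le C\eta,
\]
where the last estimate uses that the differentials of the coefficients add up to zero.

The map $\Phi U$ is $\rho_N^\infty$-equivariant.
Its components correspond to $H^1$-functions on the complete manifold $M_N$.
Applying the definition of $\lambda_0(M_N)$ to each component and summing, we obtain
\[
  \lambda_0(M_N)^{1/2}\le\frac{(\lambda'+2\ve)^{1/2}+C\eta}{1-C\eta}.
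\]
Since $\lambda'<\Lambda<\infty$, the claim follows for small $\eta$, uniformly in $N$ and $N'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We check the hypotheses of Lemma \ref{ivt}.
Condition (I1) is the monotonicity of $\lambda_0$ under coverings.

Let $N$ be the union of an increasing sequence $N_n$.
The support of a test function on $M_N$ lies in a compact connected domain with smooth boundary.
The fundamental group of this domain is finitely generated, so its image in $N$ lies in $N_n$ for all large $n$.
Then the domain lifts to $M_{N_n}$, together with the test function.
Hence $\limsup\lambda_0(M_{N_n})\le\lambda_0(M_N)$, and (I2) follows from (I1).

For (I3), suppose that $\Gamma/N$ is virtually special, and let $\eta>0$.
Theorem \ref{decomp}, applied to $\Gamma/N$, gives $N_1,\dots,N_k\supseteq N$ with quotients in $\cP$ such that $\theta(N,\bigcap N_j)<\eta$ and $\theta(N_j,\Gamma)<\eta$.
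By Lemma \ref{rules}\eqref{rb}, we then have
\begin{align}\label{steps}
  \theta\Big(N,\bigcap_jN_j\Big)<\eta
  \quad\text{and}\quad
  \theta(K\cap N_j,K)<\eta
\end{align}
for all $j$ and all normal subgroups $K$.
Proposition \ref{transfer} now yields (I3).

Since $I(\Gamma)=\lambda_0(M_0)$ and $I(1)=\Lambda$, the theorem follows from Lemma \ref{ivt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
In the setting of Section \ref{secgro}, the function $\omega$ satisfies (I1) and (I2).
It satisfies (I3) by \eqref{subadd} and Theorem \ref{slow}, applied to $\Gamma/N$.
By Lemma \ref{ivt}, it takes all values in $[0,\omega(1)]$.
For the cocompact action of $\Gamma$ on $M$, we have $\omega(N)=\omega(M_N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Let $f\ge0$ be a symmetric function with finite support on a finitely generated group.
The function $N\mapsto-\|\rho_N(f)\|$ satisfies (I1) and (I2), by \eqref{kesten}.
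It satisfies (I3), by \eqref{steps} and \eqref{norms}.
For the uniform distribution on the $2k$ letters of $F_k$, the extreme values of the norm are $1$ and $\sqrt{2k-1}/k$ \cite{Ke}.
So Lemma \ref{ivt} gives (1).

The proof of Theorem \ref{volume}, applied to the action of $F_k$ on its Cayley tree, gives (2).
Assertion (3) is Theorem \ref{critical} for the same action.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}]
We keep the notation of Section \ref{secgro} and write $\delta=\delta(\Gamma)$.
Every infinite normal subgroup satisfies $\delta/2<\delta(N)\le\delta$ \cite{AC,MYJ}.
Set $\delta^*(N)=\max\{\delta(N),\delta/2\}$, and let $f_r$ be the indicator function of $B(r)$.
We claim that
\begin{align}\label{uniform}
  e^{(r-C_0)\delta^*(N)}\le\|\rho_N(f_r)\|\le Cr\,e^{r\delta^*(N)}
\end{align}
for $r\ge C_0+1$, where $C$ does not depend on $N$ or $r$.

By \eqref{subdiv}, we have $f_r^{*2k}(N)\ge\#\big(N\cap B(2k(r-C_0))\big)$.
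By \eqref{omega}, we also have $f_r^{*2}(N)\ge\#B(r)\ge e^{(r-C_0)\delta}$.
Together with \eqref{kesten}, these two estimates give the lower bound.

For the upper bound, we use Coornaert's estimate $\#B(s)\le Ce^{\delta s}$ \cite{Cr}.
Fix $g\in\Gamma$ and integers $0\le j\le n\le r$.
Consider the elements $h$ with
\[
  n\le\ell(h)<n+1
  \quad\text{and}\quad
  2j\le\ell(g)+\ell(h)-\ell(gh)<2j+2.
\]
By hyperbolicity, $ho$ lies within distance $n-j+C$ of the point at distance $j$ from $o$ on a fixed geodesic from $o$ to $g^{-1}o$.
Hence there are at most $Ce^{\delta(n-j)}$ such elements.
Each of them satisfies $\ell(gh)\ge\ell(g)+n-2j-2$.
Summing over $j$ and $n$, we get
\[
  \sum_{h\in B(r)}e^{-\delta\ell(gh)/2}\le Cr\,e^{\delta r/2}e^{-\delta\ell(g)/2}.
\]
By induction, $f_r^{*k}(g)\le(Cr\,e^{\delta r/2})^ke^{-\delta\ell(g)/2}$.
The function $f_r^{*k}$ is supported in $B(kr)$, and
\[
  \limsup_{k\to\infty}\frac1k\log\sum_{g\in N\cap B(kr)}e^{-\delta\ell(g)/2}
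  \le r\big(\delta^*(N)-\delta/2\big).
\]
The upper bound in \eqref{uniform} now follows from \eqref{kesten}.

As in the proof of Theorem \ref{groups}(1), the functions $N\mapsto-\|\rho_N(f_r)\|$ satisfy (I1)--(I3).
Since the norms are at least one, so do the functions $N\mapsto-r^{-1}\log\|\rho_N(f_r)\|$.
By \eqref{uniform}, the latter converge uniformly to $-\delta^*$ as $r\to\infty$.
Lemma \ref{ivt} shows that $\delta^*$ takes every value $t\in[\delta/2,\delta]$.
If $\delta^*(N)=t>\delta/2$, then $N$ is infinite and $\delta(N)=t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag}
I.\,Agol,
The virtual Haken conjecture. With an appendix by I.\,Agol, D.\,Groves, and J.\,Manning.
\emph{Doc. Math.} {\bf 18} (2013), 1045--1087.

\bibitem{AC}
G.\,Arzhantseva, C.\,Cashen,
Cogrowth for group actions with strongly contracting elements.
\emph{Ergodic Theory Dynam. Systems} {\bf 40} (2020), 1738--1754.

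\bibitem{BMP1}
W.\,Ballmann, H.\,Matthiesen, P.\,Polymerakis,
On the bottom of spectra under coverings.
\emph{Math. Z.} {\bf 288} (2018), 1029--1036.

\bibitem{BMP2}
W.\,Ballmann, H.\,Matthiesen, P.\,Polymerakis,
\emph{Bottom of spectra and amenability of coverings.}
arXiv:1803.07353.

\bibitem{BHW}
N.\,Bergeron, F.\,Haglund, D.\,T.\,Wise,
Hyperplane sections in arithmetic hyperbolic manifolds.
\emph{J. Lond. Math. Soc.} (2) {\bf 83} (2011), 431--448.

\bibitem{BMT}
P.\,Bonfert-Taylor, K.\,Matsuzaki, E.\,C.\,Taylor,
Large and small covers of a hyperbolic manifold.
\emph{J. Geom. Anal.} {\bf 22} (2012), 455--470.

\bibitem{Br}
R.\,Brooks,
The fundamental group and the spectrum of the Laplacian.
\emph{Comment. Math. Helv.} {\bf 56} (1981), 581--598.

\bibitem{CN}
S.\,Campbell, G.\,A.\,Niblo,
Hilbert space compression and exactness of discrete groups.
\emph{J. Funct. Anal.} {\bf 222} (2005), 292--305.

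\bibitem{CR}
I.\,Chatterji, K.\,Ruane,
Some geometric groups with rapid decay.
\emph{Geom. Funct. Anal.} {\bf 15} (2005), 311--339.

\bibitem{Co}
J.\,M.\,Cohen,
Cogrowth and amenability of discrete groups.
\emph{J. Funct. Anal.} {\bf 48} (1982), 301--309.

\bibitem{Cr}
M.\,Coornaert,
Mesures de Patterson-Sullivan sur le bord d'un espace hyperbolique au sens de Gromov.
\emph{Pacific J. Math.} {\bf 159} (1993), 241--270.

\bibitem{CLWY}
R.\,Coulon, M.\,Louvaris, D.\,T.\,Wise, G.\,Yehuda,
\emph{On the growth spectrum of hyperbolic groups.}
Preprint.

\bibitem{Er}
A.\,Erschler,
Growth rates of small cancellation groups.
\emph{Random walks and geometry}, 421--430, de Gruyter, Berlin, 2004.

\bibitem{GKMP}
D.\,Gao, S.\,Kunnawalkam Elayavalli, A.\,Manzoor, G.\,Patchell,
\emph{A new source of purely finite matricial fields.}
Preprint.

\bibitem{Gr1}
R.\,I.\,Grigorchuk,
Symmetrical random walks on discrete groups.
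\emph{Multicomponent random systems}, 285--325, Dekker, New York, 1980.

\bibitem{Gr2}
R.\,I.\,Grigorchuk,
Degrees of growth of finitely generated groups and the theory of invariant means.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 48} (1984), 939--985.

\bibitem{GH}
R.\,Grigorchuk, P.\,de la Harpe,
Limit behaviour of exponential growth rates for finitely generated groups.
\emph{Essays on geometry and related topics}, 351--370, Monogr. Enseign. Math. 38, Geneva, 2001.

\bibitem{Ha}
M.\,Hall,
Coset representations in free groups.
\emph{Trans. Amer. Math. Soc.} {\bf 67} (1949), 421--432.

\bibitem{HW}
T.\,Hsu, D.\,T.\,Wise,
On linear and residual properties of graph products.
\emph{Michigan Math. J.} {\bf 46} (1999), 251--259.

\bibitem{Jo}
P.\,Jolissaint,
Rapidly decreasing functions in reduced $C^*$-algebras of groups.
\emph{Trans. Amer. Math. Soc.} {\bf 317} (1990), 167--196.

\bibitem{KP}
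M.\,Kassabov, I.\,Pak,
\emph{Monotone parameters on Cayley graphs of finitely generated groups.}
Preprint, 2024.

\bibitem{Ke}
H.\,Kesten,
Symmetric random walks on groups.
\emph{Trans. Amer. Math. Soc.} {\bf 92} (1959), 336--354.

\bibitem{LWY}
M.\,Louvaris, D.\,T.\,Wise, G.\,Yehuda,
\emph{Density of growth-rates of subgroups of a free group and the non-backtracking spectrum of the configuration model.}
Preprint, 2024.

\bibitem{MT}
M.\,Magee, J.\,Thomas,
\emph{Strongly convergent unitary representations of right-angled Artin groups.}
Preprint, 2023.

\bibitem{MYJ}
K.\,Matsuzaki, Y.\,Yabuki, J.\,Jaerisch,
Normalizer, divergence type, and Patterson measure for discrete groups of the Gromov hyperbolic space.
\emph{Groups Geom. Dyn.} {\bf 14} (2020), 369--411.

\bibitem{Po}
P.\,Polymerakis,
\emph{Coverings preserving the bottom of the spectrum.}
arXiv:1811.07844.

\bibitem{Wi}
D.\,T.\,Wise,
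\emph{The structure of groups with a quasiconvex hierarchy.}
Ann. of Math. Stud. 209, Princeton Univ. Press, Princeton, 2021.

\end{thebibliography}
\end{document}
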